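\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\cD{{\mathcal D}}
\def\cK{{\mathcal K}}
\def\cN{{\mathcal N}}
\def\cA{{\mathcal A}}
\def\cS{{\mathcal S}}
\def\cT{{\mathcal T}}
\def\e{\varepsilon}
\def\vr{\varphi}
\def\ga{\gamma}
\def\La{\Lambda}
\def\Th{\Theta}
\def\pa{\partial}
\def\id{\mathrm{id}}

\theoremstyle{plain}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\swapnumbers
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Corollary}[Thm]{Corollary}
\newtheorem{Proposition}[Thm]{Proposition}
\numberwithin{equation}{section}

\title{Stable area preserving maps which are not Anosov}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a $C^\infty$ area preserving diffeomorphism of the torus whose small analytic area preserving perturbations are all conjugate, have only hyperbolic periodic points, and are never Anosov. In class $C^k$ we obtain the same for all $C^{50k}$ small perturbations. It follows that Newhouse's dichotomy is not prevalent in the $C^\infty$ category.
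\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

Let $\T^2=\R^2/\Z^2$ and let $\cD^r$, $1\le r\le\infty$, be the group of $C^r$ diffeomorphisms of $\T^2$ which preserve the area form. A periodic point is {\it hyperbolic} if its multipliers are off the unit circle. A diffeomorphism is {\it Anosov} if the whole torus is a uniformly hyperbolic set. We shall call $g\in\cD^1$ {\it critical} if
\begin{enumerate}[(i)]
\item $g$ is topologically conjugate to a hyperbolic automorphism of $\T^2$,
\item all the periodic points of $g$ are hyperbolic, and all the intersections of their stable and unstable manifolds are transversal,
\item $g$ is not Anosov.
\end{enumerate}

Three classical theorems describe a $C^1$ generic area preserving map of a closed surface. Its periodic points are dense (Pugh, Robinson~\cite{PR}). Its saddles have homoclinic orbits (Takens~\cite{Tak}). It is Anosov or it has elliptic periodic points (Newhouse~\cite{New}). Much work has gone into carrying them to the $C^\infty$ topology, and it has succeeded for the first two. Homoclinic orbits were obtained by Pixton~\cite{Pix}, Oliveira~\cite{Ol} and Le Calvez, Sambarino~\cite{LS} for maps, and by Contreras, Oliveira~\cite{CO} for geodesic flows. Smooth closing lemmas were obtained by Irie~\cite{Irie} for Reeb flows, by Asaoka, Irie~\cite{AI} for Hamiltonian maps and recently by Liu, Ures~\cite{LU} for geodesic flows.

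The third theorem has resisted. It is conjectured that if all the maps which are $C^r$ close to $f$ have only hyperbolic periodic points, then $f$ is Anosov; see Berger, Turaev~\cite[\S1.7]{BT}. This is the conservative form of a conjecture of Ma\~n\'e~\cite{Mane} and is closely tied to the stability conjecture of Palis, Smale~\cite{PS}. For geodesic flows of surfaces the corresponding results are known in the $C^2$ topology of metrics, \cite{CO2}, \cite{CM}.

In Irie's closing lemma the perturbation can be named in advance: any nonnegative bump function will do. We prove that nothing of this kind holds for Newhouse's theorem. There are maps which are not Anosov and which no small smooth perturbation is able to destabilize, or to make Anosov.

\begin{MainThm}\label{TA}
For every integer $k\ge2$ there are $f\in\cD^k$ and $\delta>0$ such that $f\circ\psi$ is critical for every $\psi\in\cD^{50k}$ with $\|\psi-\id\|_{C^{50k}}<\delta$.
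\end{MainThm}

Thus $f$ is structurally stable under smooth conservative perturbations, which create neither elliptic points nor homoclinic tangencies. The map $f$ can itself be made $C^\infty$ if the derivatives of the perturbations obey some bounds, however large.

\begin{MainThm}\label{TB}
There is $\delta>0$ with the following property. Let $\cK\subset\cD^\infty$ be bounded in every $C^m$ norm, with $\|\psi-\id\|_{C^{100}}<\delta$ for all $\psi\in\cK$. Then there is $f\in\cD^\infty$ such that $f\circ\psi$ is critical for every $\psi\in\cK$.
\end{MainThm}

Taking the bounds $\|\psi-\id\|_{C^m}\le(m!)^2$ and using Cauchy's estimates we get

\begin{Corollary}
There is $f\in\cD^\infty$ such that, for every $s>0$, the map $f\circ\psi$ is critical whenever $\psi\in\cD^\infty$ is analytic and close enough to the identity on the complex strip of width $s$.
\end{Corollary}

A Borel subset $E$ of the Polish group $\cD^\infty$ is {\it Haar null} if there is a Borel probability $\nu$ with $\nu(aEb)=0$ for all $a,b\in\cD^\infty$. The complement of such a set is called {\it prevalent}. This is the usual meaning of ``almost every'' in infinite dimensions, \cite{Chr}, \cite{HSY}.

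\begin{Corollary}\label{Cprev}
No Haar null subset of $\cD^\infty$ contains all the critical maps. In particular it is not true that a prevalent $f\in\cD^\infty$ is Anosov, or has a non hyperbolic periodic point, or has a homoclinic tangency.
\end{Corollary}

Indeed, any $\nu$ gives positive measure to a set $a\cK$, with $\cK$ compact and as in theorem~\ref{TB}. If $E$ contains the critical maps then $a\cK\subset af^{-1}E$.

These theorems do not decide the conjecture in its original form. In theorem~\ref{TA} the perturbations are smoother than $f$, and in theorem~\ref{TB} the map $f$ depends on $\cK$. Neither gives an open subset of some $\cD^r$, and we do not treat geodesic flows. What they show is that the conjecture is false with a loss of derivatives and false in the sense of prevalence. Any proof of it has to use perturbations adapted to the fine structure of the given map.

Individual maps which are conjugate to Anosov maps without being Anosov are well known. They have a neutral fixed point as in Katok~\cite{Kat}, or a cubic tangency as in Enrich~\cite{Enr} and Bonatti, D\'iaz, Vuillemin~\cite{BDV}, and a typical perturbation removes the degeneracy. The closest result that we know is the conditional stability of smooth pseudo-Anosov maps, Gerber, Katok~\cite{GK}, where the perturbation must respect the jets at the singular points. Here the perturbation satisfies no equation. See also Wang~\cite{Wang} for individual $C^2$ convex hypersurfaces with only hyperbolic closed characteristics.

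Our $f$ is a twist map. The second variation of its action is nonnegative along all orbits, and the bottom of its spectrum is zero. The difficulty is to keep it exactly at zero. A perturbation changes the second variation directly, and it also displaces the orbit. We design finite pieces of orbit for which these two effects cancel to high order. The pieces are the steps of a new system of the same kind, and we repeat the construction at all scales.

Two ideas are borrowed. Cancelling an unknown error by a composite sequence, and nesting such sequences, is the principle of concatenated dynamical decoupling~\cite{KL} and of hierarchical error correction~\cite{Gacs}. Using long thin boxes to obtain a large renormalized effect from a $C^k$ small change comes from Gonchenko, Turaev, Shilnikov~\cite{GTS}; see also \cite{BT}.

In section~\ref{s2} we deduce the theorems from an inequality for the second variation. Section~\ref{s3} constructs the pieces of orbit and section~\ref{s4} the renormalization step. In section~\ref{s5} we assemble $f$ and prove the inequality.

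\section{Proof of Theorems A and B.}\label{s2}

\subsection{Twist maps.}
Let $S(x,x')=xx'+h(x,x')$, where $h$ is smooth, $\Z^2$-periodic and $|\pa_1\pa_2h|\le\frac12$. The relations $y=-\pa_1S$, $y'=\pa_2S$ define a map $f_0:(x,y)\mapsto(x',y')$ in $\cD^\infty$. Let $W:\R\to\R$ satisfy $W'(x+1)=W'(x)+M$, where $M\ge3$ is an integer. Our example is
$$
f=\Phi_W\circ f_0,\qquad \Phi_W(x,y)=(x,y+W'(x)).
$$
It is homotopic to a hyperbolic automorphism of trace $-M$.

If $\psi$ is $C^1$ close to the identity, then $f_0\circ\psi$ has a generating function $S+\vr$ with $d\vr$ periodic. The $C^m$ norm of $d\vr$ is small, or bounded, when that of $\psi-\id$ is. Observe that $\vr$ does not depend on $W$. The orbits of the lift of $g=f\circ\psi$ are the sequences with
\begin{equation}\label{EL0}
W'(x_j)+\pa_2(S+\vr)(x_{j-1},x_j)+\pa_1(S+\vr)(x_j,x_{j+1})=0 .
\end{equation}
We call $j$ a {\it site} and $x_j$ its {\it position}. The second variation along an orbit is
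$$
H(\xi)=\sum_jW''(x_j)\,\xi_j^2+\sum_jD^2(S+\vr)(x_j,x_{j+1})\big[(\xi_j,\xi_{j+1})\big]^2 .
$$
Its coefficients are bounded, and those next to the diagonal are bounded away from zero. Solutions of the linearization of \eqref{EL0} are called {\it Jacobi fields}.

\begin{Proposition}\label{Pmain}
Given $k$, one can choose $\delta$, $h$ and $W\in C^{k+1}$ so that the following holds for all $\psi$ as in theorem~\ref{TA}. There is $\delta$ such that, given $\cK$ as in theorem~\ref{TB}, one can choose $h$ and $W\in C^\infty$ so that it holds for all $\psi\in\cK$.

For each $n\ge1$ there are $c_n>0$, an interval $J_n$ and a compact set $X_n$ in $\R/\Z$, and a compact family of orbit segments of $g$ of bounded length, called $n$-edges, such that:
\begin{enumerate}[(a)]
\item An $n$-edge has at least $2^n$ steps. Its two end positions are in $J_n$ and the others are not. All its positions are in $X_n$, and the measure $|X_n|$ tends to $0$.
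\item Along any orbit, $H(\xi)\ge c_n\sum'\xi_j^2$ for all finitely supported $\xi$. The sum is over the sites which belong to no $n$-edge of that orbit.
\item The infimum of $H(\xi)/\sum\xi_j^2$, over all orbits and finitely supported $\xi\neq0$, is zero.
\end{enumerate}
\end{Proposition}

This is proved in section~\ref{s5}. We now show that it makes $g$ critical.

\subsection{Periodic points and transversality.}
By (a), an orbit of period less than $2^n$ contains no $n$-edge. So $H(\xi)\ge c_n\sum\xi_j^2$ along it. If the orbit were not hyperbolic it would have a bounded Jacobi field with $\sum\xi_j^2=\infty$. But $H$ is bounded on the truncations of a bounded Jacobi field. Hence every periodic orbit is hyperbolic.

A non transversal homoclinic or heteroclinic orbit has a Jacobi field $\xi\ne0$ which decays at both ends. Then $H$ tends to $0$ on its truncations. Let $2^n$ exceed the period of the forward limit orbit. If arbitrarily large sites belonged to $n$-edges, by compactness the limit orbit would contain one. Thus (b) gives $\xi_j=0$ for all large $j$, and so $\xi=0$, which is absurd.

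\subsection{The conjugacy.}
By Franks~\cite{Fr}, $g$ is semiconjugate to the hyperbolic automorphism in its homotopy class, by a continuous surjection which identifies two points exactly when they have lifts whose orbits stay at bounded distance. So it is enough to prove that two solutions $x$, $x^*$ of \eqref{EL0} with $\Delta_j=|x_j-x_j^*|$ bounded are equal.

Since $H\ge0$, a nonzero Jacobi field cannot vanish at two sites. Otherwise its truncation between them would be in the kernel of $H$, and so would be a Jacobi field. Hence, for fixed $x_{-m}$, the map $x_{-m+1}\mapsto x_m$ has nonzero derivative. It is onto because it is at bounded distance from a nonconstant linear map. Therefore solutions on $[-m,m]$ are determined by their end values, and are $C^1$ functions of them.

Interpolate linearly the end values of $x$ and $x^*$ to get solutions $x^t$, $0\le t\le1$. Let $\xi=\pa_tx^t$ on $[-m,m]$, extended by zero. It minimizes $H$ among vectors supported in $[-m,m]$ with the same end values. So $H(\xi)\le C(\Delta_{-m}^2+\Delta_m^2)$.

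Given $0<d<1$, choose $n$ with $|X_n|<d/4$. If $\Delta_j\ge d$, then $x_j^t$ sweeps a set of measure at least $d/2$ outside the lift of $X_n$. So the integral of $\xi_j^2$ over $\{t:x^t_j\notin X_n\}$ is at least $d^2/4$. Integrating (b) in $t$ gives
$$
\#\{|j|\le m:\Delta_j\ge d\}\le C(d)\,(\Delta_{-m}^2+\Delta_m^2).
$$
The right side is bounded in $m$ for each $d$, so $\Delta_j\to0$ as $|j|\to\infty$. Then the right side tends to $0$, and so $\Delta_j\equiv0$.

\subsection{The map is not Anosov.}
For an Anosov twist map, the operators on $\ell^2(\Z)$ defined by $H$ along the orbits have uniformly bounded inverses, Aubry, MacKay, Baesens~\cite{AMB}. Since $H\ge0$, this is incompatible with (c). Theorems~\ref{TA} and~\ref{TB} follow. \qed

\section{Words which do not feel the perturbation.}\label{s3}

\subsection{Letters, cells and noise.}
Fix integers $D>r>2$ and write $I=[-1,1]$. The {\it letters} are $0,1,2$. A {\it cell} is an ordered pair of letters. The five cells
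$$
02,\quad12,\quad10,\quad20,\quad21
$$
are called {\it free}. We use two facts about them. First, the free cells are the edges of a connected bipartite graph on three first letters and three second letters. Second, the word $0202121$, repeated periodically, has odd period and its consecutive pairs are exactly the free cells.

The directed graph of free cells is strongly connected and has cycles of lengths $2$ and $3$. So for any large $s$ there is a word $e_0\dots e_{s-1}$ with prescribed first and last letters, whose consecutive pairs are free, and which is this periodic word except for a prefix and a suffix of bounded length. We call it a {\it half-word}. Its sites are $0,\dots,s$, and the cell of an interior site $j$ is $e_{j-1}e_j$.

A {\it noise} is a triple $\vr=(\vr_e)$ of functions on $I^2$. It is {\it normalized} if $\vr_e(0,0)=0$ for all $e$ and $\vr_0(x,0)\equiv0$. Any noise is normalized by subtracting constants and the term $\zeta(x)-\zeta(x')$, where $\zeta(x)=\vr_0(x,0)$. Let $\cN$ be the space of normalized polynomial noises of degree less than $D$. Let $\cN_1\subset\cN$ be the subspace of linear ones.

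Given positions $b_0,\dots,b_s$ in the interior of $I$ and polynomials $P_j(y)=\frac12K_jy^2+O(y^3)$, consider the action
$$
\cA(y)=\sum_{j=0}^{s-1}\big[y_jy_{j+1}+\vr_{e_j}(b_j+y_j,b_{j+1}+y_{j+1})\big]+\sum_{j=1}^{s-1}P_j(y_j).
$$
Let $\cS(z;\vr)$ be its critical value near $y=0$ with fixed ends $z=(y_0,y_s)$. It is defined for small $z$ and $\vr$ by (i) below. The {\it response} to $\vr$ is $\pa_t\cS(z;t\vr)|_{t=0}$.

\begin{Lemma}\label{Lword}
Let $N$ be large and $s\in\{N,N+1\}$. There are numbers $K_j\in[1.99,2.01]$ independent of the positions, and a block of consecutive sites in $[2,s-2]$, with the following property. For all positions outside a proper algebraic subset one can choose the $P_j$, quadratic outside the block, so that:
\begin{enumerate}[(i)]
\item For $\vr=0$, in the variables $\eta_j=(-1)^jy_j$ the Hessian of $\cA$ at $0$ is
$$
Q=\sum_{j=0}^{s-1}\ga_j\ga_{j+1}\Big(\frac{\eta_{j+1}}{\ga_{j+1}}-\frac{\eta_j}{\ga_j}\Big)^2-\eta_0^2-\eta_s^2,
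$$
where $\ga_j\in[0.99,1.01]$, $\ga_0=\ga_1=\ga_{s-1}=\ga_s=1$ and $\sum_{j<s}(\ga_j\ga_{j+1})^{-1}=N$.
\item $\cS(z;0)$ is a quadratic form up to $O(|z|^{r+1})$.
\item The response to $\vr\in\cN$ has no terms of degrees $2,\dots,r-1$. If $\vr\in\cN_1$ it has none of degree $1$ either.
\end{enumerate}
\end{Lemma}

By (i), the minimum of $Q$ with fixed ends is
\begin{equation}\label{eq}
q(\eta_0,\eta_s)=-A(\eta_0^2+\eta_s^2)-\tfrac2N\,\eta_0\eta_s,\qquad A=1-\tfrac1N .
\end{equation}

The proof occupies the rest of this section. Let $\ell_j\in\cN^*$ be the derivative in $y_j$, at $y=0$, of the noise terms of $\cA$. At an interior site
$$
\ell_j(\vr)=\pa_2\vr_{e_{j-1}}(b_{j-1},b_j)+\pa_1\vr_{e_j}(b_j,b_{j+1}).
$$
On $\cN_1$ it depends only on the cell. By the first fact and the normalization,
\begin{equation}\label{inj}
\text{a noise in $\cN_1$ which is annihilated by $\ell_j$ in all free cells is zero.}
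\end{equation}

\subsection{The choice of the block.}\label{sblock}
Consider the periodic word, with $K_j=2$ at all sites. The solutions of the linear equation $y_{j-1}+2y_j+y_{j+1}=0$ are $L_j=(-1)^j(X+jY)$. We regard $L_j$ as a linear form in $(X,Y)$. Let $d_j\in\cN^*$ solve
\begin{equation}\label{ed}
d_{j-1}+2d_j+d_{j+1}=-\ell_j .
\end{equation}
Let $\mathcal P_a$ denote the homogeneous polynomials of degree $a$ in $(X,Y)$. We claim that for each $a\ge2$ there is $n_0$ such that, for generic positions,
\begin{equation}\label{span}
\text{the vectors }\big(L_j^{a+1},\,L_j^a\otimes d_j\big),\ 1\le j\le n_0,\ \text{ span }\ \mathcal P_{a+1}\oplus(\mathcal P_a\otimes\cN^*).
\end{equation}

Adding a homogeneous solution to $d$ changes the second component by a linear function of the first. So we may assume $d_1=d_2=0$. Then $d_j$ depends only on the $b_i$ with $i\le j$. Since the condition is algebraic, one example with arbitrary real positions is enough.

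Take a finite sequence of positions for which the span has maximal dimension, and suppose that it is not everything. Then a nonzero functional annihilates all the vectors, for every continuation of the sequence. This means that
\begin{equation}\label{rel}
(-1)^jp(j)+d_j(\omega(j))=0,
\end{equation}
where $p$ is a real polynomial and $\omega$ a polynomial with values in $\cN$, not both zero.

For large $j$, differentiate \eqref{rel} in $b_j$. We get $\pa_1\pa_2\,\omega(j)_{e_{j-1}}\equiv0$. Each letter occurs infinitely often, so for all real $t$ we have $\omega(t)_e=G_e(x)+G^*_e(x')$. Now $d_j(\omega(t))$ is independent of $b_j$. Differentiating in $b_j$ the relation at $j+1$, we get in the same way $(G^*_e)''+G_{e'}''\equiv0$ for every free cell $ee'$. By connectedness and the normalization $G_0''=0$, it follows that $\omega(t)\in\cN_1$.

On $\cN_1$ the sequence $\ell_j$ has period $7$. Since $-1$ is not a seventh root of unity, \eqref{ed} has there a solution $\pi_j$ of period $7$, and $d_j-\pi_j$ is $(-1)^j$ times an affine function of $j$. So \eqref{rel} says that $\pi_j(\omega(j))$ is $(-1)^j$ times a polynomial. Each residue class modulo $7$ contains infinitely many $j$ of both parities. Hence $\pi_j(\omega(t))=0$ for all $j$ and $t$. Then $\ell_j(\omega(t))=0$, and \eqref{inj} gives $\omega=0$. Thus $p=0$ as well, and the claim is proved.

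Take $n_0$ valid for all $2\le a\le r-1$. The block consists of $n_0$ consecutive sites near the beginning of the periodic part of the half-word. Fix $N_0$, independent of $N$, beyond the block and its neighbors.

\subsection{The quadratic terms.}
For positive $\ga_j$, equal to $1$ when $j\le N_0$ or $j\ge s-1$, put
$$
K_j=\frac{\ga_{j-1}+\ga_{j+1}}{\ga_j},\qquad t_j=\sum_{i<j}\frac1{\ga_i\ga_{i+1}} .
$$
Then the Hessian is $Q$, and the linear equation has the solutions $(-1)^j\ga_j$ and $(-1)^j\ga_jt_j$. The term of degree one in the response is $\sum_j\ell_j(\vr)y_j$, where $y$ is the linear solution with ends $z$. So we need, on $\cN_1$,
\begin{equation}\label{bal}
\sum_{j=0}^s(-1)^j\ga_j\ell_j=0,\qquad \sum_{j=0}^s(-1)^j\ga_j\frac{t_j}N\,\ell_j=0,\qquad t_s-N=0 .
\end{equation}
For $N_0<j<s-1$ set
$$
\ga_j=1+\tfrac1N\Big[(-1)^j\ell_j\big(w_0+\tfrac jNw_1\big)+w_2\Big],\qquad w=(w_0,w_1,w_2)\in\cN_1\times\cN_1\times\R .
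$$
The partial sums of $(-1)^j\ell_j$ are bounded, because the period is odd. The increments of $t_j-j$ are $O(1/N)$. Summing by parts, the left sides of \eqref{bal} are
$$
c_N+\Big(\Gamma\big(w_0+\tfrac12w_1\big),\ \Gamma\big(\tfrac12w_0+\tfrac13w_1\big),\ -2w_2\Big)+o(1),
$$
uniformly for bounded $w$ as $N\to\infty$. Here $c_N$ is bounded and independent of $w$, and $\Gamma$ is the mean of $\ell_j\otimes\ell_j$ over a period. By \eqref{inj}, $\Gamma$ is positive definite. So the linear part is invertible, and Brouwer's theorem gives a solution $w$ in a ball independent of $N$. Then $\ga_j$ and $K_j/2$ are $1+O(1/N)$. This proves (i) and the last assertion in (iii).

\subsection{The higher order terms.}
For $a=2,\dots,r-1$ in turn, add $\kappa_jy^{a+1}$ to $P_j$ at the sites of the block. Let $L_j(z)$ be the linear solution with ends $z$. On the block it has the form used in \S\ref{sblock}. Let $G$ be the inverse of the Hessian matrix with fixed ends.

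The function $\cS(z;0)$ changes by $\sum\kappa_jL_j^{a+1}+O(|z|^{a+2})$. The critical point changes by $-(a+1)\sum_jG_{ij}\kappa_jL_j^a+O(|z|^{a+1})$ at the site $i$. Hence the response changes by
$$
(a+1)\sum_j\kappa_jL_j^a\,d_j(\vr)+O(|z|^{a+1}),\qquad d=-G\ell .
$$
This $d$ satisfies \eqref{ed} on the block. By \eqref{span} we can choose the $\kappa_j$ to cancel both the term of degree $a+1$ in $\cS(z;0)$ and the term of degree $a$ in the response. Lower degrees are not affected. This proves lemma~\ref{Lword}. \qed

\section{The renormalization step.}\label{s4}

\subsection{Systems and designs.}\label{sdes}
A {\it system} consists of a potential $V\in C^2(I)$ and three functions
$$
S_e(x,x')=xx'+p_ex+q_ex'+\vr_e(x,x'),
$$
where $\vr$ is a normalized noise. The {\it force} of the cell $ee'$ is $F_{ee'}=-q_e-p_{e'}$. Positions $x_0,\dots,x_m\in I$ and letters $e_0,\dots,e_{m-1}$ satisfy {\it the equation} at an interior site $j$ if
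\begin{equation}\label{EL}
V'(x_j)+\pa_2S_{e_{j-1}}(x_{j-1},x_j)+\pa_1S_{e_j}(x_j,x_{j+1})=0 .
\end{equation}
Up to noise, this reads $V'(x_j)=F_{e_{j-1}e_j}-x_{j-1}-x_{j+1}$.

Fix $k\ge2$ and put $r=40k$, $D=50k$. For each ordering of the nine cells we now fix a {\it design of order $k$}.

For each letter $e$ take a half-word of length $N$ from the letter $1$ to $e$, and one of length $N+1$ from $e$ to $0$. Their concatenation is the {\it link} of $e$. Its middle site has the cell $ee$, and we give its two ends the cell $01$. These four cells are not free. Take $N\ge100$ as in lemma~\ref{Lword}, and then a number $\Th$ which is very large in terms of $N$.

Let $m_c$ be the points $-0.4,-0.3,\dots,0.4$, assigned to the cells $c$ in the given order. The ends of all links have a position $u$ with $|u-m_{01}|<1/\Th$. The middle site of the link of $e$ has a position $v_e$ with $|v_e-m_{ee}|<1/\Th$. The other sites are called {\it ordinary}. Their positions are first defined by
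$$
3\Th\,(b_j-m_c)=-b_{j-1}-b_{j+1},\qquad c\text{ the cell of }j .
$$
Then $|b_j-m_c|<1/\Th$, and $b_j=\alpha u+\alpha'v_e+\text{const}$. In a half-word of length $s$, the sign of $\alpha\alpha'$ is $(-1)^s$ and $|\alpha'/\alpha|$ is strictly monotone in $j$. So these affine functions are all different, and for generic $u$, $v_e$ the positions are distinct.

Perturb all the positions slightly, so that they become rationally independent and lemma~\ref{Lword} applies. For two ordinary sites in the same cell, the difference quotient of $-b_{j-1}-b_{j+1}$ with respect to $b_j$ is still larger than $2.5\,\Th$. Choose the polynomials $P_j$ by the lemma. This completes the design.

From now on $C$ denotes constants which depend on the design, and $\La$ is a parameter which is large in terms of it. Put
$$
\rho=\La^{-1/k},\qquad \e=\frac1{N^2\La},\qquad \mu=\frac1{2\La}.
$$
A system is {\it adapted} to the design and to $\La$ if its forces are in the given order, differ by at least $\La$, and the following conditions hold. The intervals in (V1)--(V3) are called {\it windows}.
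\begin{enumerate}[(V1)]
\item At an ordinary position in the cell $c$, $V'(b_j)=F_c-b_{j-1}-b_{j+1}$. On the interval $|x-b_j|\le2R_j\rho$ we have $P_j''(x-b_j)\le V''(x)\le2\Th$. On its inner half $V''(x)=P_j''(x-b_j)$.
\item $V'(v_e)$ is given by the same formula, and $V''=2A+\La$ on $|x-v_e|\le R\rho$.
\item On $J=[u-\rho,u+\rho]$,
$$
V'(u+\rho x)=F_{01}+2(A+\e)\rho x+\rho\e\,\hat V'(x),
$$
where $\hat V''\ge0$ and $\hat V'(\pm1)=\pm3/(\rho\e)$.
\item $V''\ge2\Th$ outside the windows.
\item $|\nabla\vr_e(0)|\le\La^{-20}$, $\|\pa^m\vr_e\|_\infty\le\La^{-30}$ for $2\le m\le D$, and $\|\pa^D\vr_e\|_\infty\le\La^{-40}$.
\end{enumerate}
The constants $R_j$ and $R$ do not depend on $\La$. They are chosen in \S\ref{slink}. In every window $V''\ge1.9$, and in the windows of the cell $c$ we have $|V'-F_c|\le C\La\rho<\La/4$.

\subsection{The new system.}\label{slink}
Give the ends of the link of $e$ the positions $u+y$, $u+y'$, with $|y|,|y'|\le\rho$. In \eqref{EL} replace $V$ by the polynomial which represents it near each position of the link. When $y=y'=0$ and $\vr=0$, the positions of the design are a solution. So by lemma~\ref{Lword}.(i) there is a solution within $C\rho$ of them.

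Here $C$ is uniform in $\La$. Indeed, the displacement $w$ of the middle site solves
\begin{equation}\label{ew}
w=-(2A+\La)^{-1}\pa_w\big[\cS_1(y,w;\vr)+\cS_2(w,y';\vr)\big],
\end{equation}
where $\cS_1$, $\cS_2$ belong to the two half-words. For the same reason all the derivatives below are uniform in $\La$.

The radii are chosen in three steps.
\begin{enumerate}
\item Take all the $R_j$ and $R$ so large that this solution lies in the inner halves of the windows. It then solves \eqref{EL}.
\item Enlarge the $R_j$ of the blocks so that the same holds for the solution on a block, whenever its two neighbors are anywhere in their windows.
\item Enlarge $R$ so that the following holds. If \eqref{EL} is satisfied at a site in the ordinary window next to $v_e$, and one neighbor is in the next ordinary window, then the other neighbor is in the window of $v_e$.
\end{enumerate}
With fixed ends, the action of a link or of a block is strictly convex on the product of its windows. So these are the only solutions there. We also call {\it links} the solutions found in step 1.

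Let $\cT_e(y,y')$ be the critical value of $\sum S_{e_j}+\sum V$ on the link, with $V$ summed over interior sites only. Let $b'_e$ and $b''_e$ be the first and last ordinary positions. The link has an odd number of steps. So by \eqref{eq} and lemma~\ref{Lword}.(ii), for $\vr=0$,
$$
\cT_e=\text{const}+(p_1+b'_e)y+(q_0+b''_e)y'-\tfrac12(A+\e)(y^2+y'^2)+\e yy'+O\big(|(y,y')|^{r+1}\big).
$$
Define the {\it new system} by the potential $\hat V$ and the functions
\begin{align*}
\hat S_e(x,x')&=\frac1{\rho^2\e}\Big[\cT_e(\rho x,\rho x')-p_1\rho x-q_0\rho x'+\tfrac12(A+\e)\rho^2(x^2+x'^2)\Big]\\
&=xx'+\frac{b'_e}{\rho\e}\,x+\frac{b''_e}{\rho\e}\,x'+\hat\vr_e(x,x'),
\end{align*}
after normalizing $\hat\vr$. Normalization does not change the equation. By (V3), equation \eqref{EL} at the common end of two links is exactly the equation of the new system.

The new forces are $-(b''_e+b'_{e'})/(\rho\e)$. They do not depend on $\vr$ and their size is at most $1/(\rho\e)$. By rational independence they differ by at least $1/(C\rho\e)\ge2\La$. Also $\hat\vr$ does not depend on $\hat V$.

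\begin{Lemma}\label{Lnoise}
The noise $\hat\vr$ satisfies {\rm(V5)} with $2\La$ in place of $\La$. If $m>D$ and $\|\vr\|_{C^{m-1}}\le1$, then
\begin{equation}\label{high}
\|\pa^m\hat\vr\|_\infty\le C_m\La^{-48}\big(1+\|\pa^m\vr\|_\infty\big).
\end{equation}
\end{Lemma}

\begin{proof}
We have $(\rho^2\e)^{-1}\le C\La^2$, $\rho^r=\La^{-40}$ and $\rho^D=\La^{-50}$. The derivatives of $\cT_e$ of orders $2$ to $D$ are bounded by $C$. So those of $\hat\vr$ of orders $r$ to $D$ are at most $C\La^{-38}$, and those of order $D$ are at most $C\La^{-48}$. The $m$-th derivative of a nondegenerate critical value is affine in the $m$-th derivatives of the data, with coefficients controlled by the lower ones. This gives \eqref{high}.

It remains to estimate the $(r-1)$-jet of $\cT_e$ at the origin. It is a $C^2$ function of $\vr\in C^D$. So it differs from its value at $\vr=0$ by a term linear in $\vr$, plus $O(\|\vr\|_{C^D}^2)=O(\La^{-40})$.

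The linear term is the sum of the responses of the two half-words, evaluated on the solution $w(y,y')$ of \eqref{ew} for $\vr=0$. By lemma~\ref{Lword}.(ii), this $w$ is linear up to terms of order $r$. So lemma~\ref{Lword}.(iii) holds for the link as well.

By (V5), $\vr$ is within $C\La^{-40}$ of $\cN$ and within $C\La^{-30}$ of $\cN_1$, in the $C^D$ norm. Hence the coefficients of degrees $2,\dots,r-1$ change by $O(\La^{-40})$, and those of degree $1$ by $O(\La^{-30})$. Taylor's formula now gives
$$
|\nabla\hat\vr_e(0)|\le C\La^{-28},\qquad \|\pa^m\hat\vr_e\|_\infty\le C\La^{-38}\quad(2\le m\le D).
$$
All these bounds hold both before and after normalization.
\end{proof}

\subsection{The second variation.}
A {\it chain} is a finite sequence of positions $x_0,\dots,x_m\in I$ and letters, $m\ge0$, which satisfies \eqref{EL} at each interior site lying in a window. Write
$$
H^\mu(\xi)=\sum_{j=0}^mV''(x_j)\xi_j^2+\sum_{j=0}^{m-1}D^2S_{e_j}\big[(\xi_j,\xi_{j+1})\big]^2-\mu(\xi_0^2+\xi_m^2).
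$$
A site is a {\it wall} if it lies in no window. An interior site is a {\it $u$-junction} if it lies in $J$, and a {\it $v$-junction} if it lies in the window of some $v_e$. An {\it arm} is a maximal run of sites which are neither walls nor junctions.

Each maximal sequence of $u$-junctions joined by links is a chain of the new system, possibly with a single site. We call these the {\it derived chains}. A {\it stop} is a wall, or a $v$-junction which is not the middle of a link between two $u$-junctions.

\begin{Proposition}\label{Pstep}
For every chain of an adapted system,
$$
H^\mu(\xi)\ \ge\ \tfrac1{100}\sum_{\rm stops}\xi_j^2+\e\sum_{\rm derived\ chains}\hat H^{\mu/2}(\xi).
$$
A run of interior sites without stops is a concatenation of links, except for at most $2N+2$ sites at each end.
\end{Proposition}

\begin{proof}
{\it Neighbors.} If an interior site lies in a window, then its two letters form the cell of that window, because the forces differ by at least $\La$. In particular two $u$-junctions are never consecutive.

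Suppose that the window is the ordinary one at $b_j$, and that both neighbors lie in windows, centered at $b$ and $b^*$. Then \eqref{EL} gives $b+b^*=b_{j-1}+b_{j+1}+O(\rho)$. By rational independence $\{b,b^*\}=\{b_{j-1},b_{j+1}\}$.

So an arm follows a half-word, in one direction or the other, if it has at least three sites, or if it has two sites and touches a junction. An arm between two junctions is a whole half-word. It is traversed forwards, since otherwise the cells would force $e_{j-1}=e_{j+1}$ all along the word. We call such an arm {\it complete}.

A $v$-junction with two complete arms is the middle of a link, by the uniqueness in \S\ref{slink}. Two consecutive junctions include a stop. An arm has at most $N+2$ sites. These facts give the last assertion.

{\it A full half-word.} Use the variables $\eta_j=(-1)^j\xi_j$. Suppose that consecutive sites run through all the ordinary windows of a half-word. Then the terms of these sites and of their steps are at least
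\begin{equation}\label{full}
q(\eta_0,\eta_s)-\theta(\eta_0^2+\eta_s^2),\qquad\theta=C\La^{-20}.
\end{equation}
Indeed, $V''\ge K_j$ outside the block. By the second choice of radii, the block carries the polynomial solution. For $\vr=0$ the transfer map of the half-word is linear up to terms of order $r$, by lemma~\ref{Lword}.(ii). The same holds for the block, since the other sites act linearly. So eliminating the variables of the block gives the same form as in $Q$, up to $O(\rho^{r-1})+O(\La^{-20})$. This proves \eqref{full}.

{\it Walls.} On a step from a wall $i$ to a site $j$ use $-2\eta_i\eta_j\ge-\frac\Th4\eta_i^2-\frac4\Th\eta_j^2$. Each wall keeps at least $\Th\eta_i^2$. The other site is charged $4/\Th$, just as an end of the chain is charged $\mu$.

We call {\it small errors} these charges and the terms $O(\rho)$ which come from the noise and from the $P_j$. By the choice of $\Th$ and $\La$, they do not affect finitely many strict inequalities between quadratic forms that depend only on the $K_j$.

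An arm which touches no junction contributes a nonnegative amount. If it has at most two sites this follows from $V''\ge1.9$. Otherwise its form is, up to small errors, at least a restriction of the positive definite form $Q+2A(\eta_0^2+\eta_s^2)$.

{\it The sides of a junction.} Say that a side of a junction, with variable $\eta$, {\it costs} $c$ if the terms on that side are at least $-c\eta^2$. We go through the sides which are not complete arms. Recall that $A\ge0.99$.
\begin{itemize}
\item A wall, or an arm with one site, costs at most $A$.
\item For two consecutive junctions use $-2\eta\eta'\ge-0.95\,\eta^2-\eta'^2/0.95$, where $\eta$ is at the $u$-junction if there is one. This costs at most $A$ to a $u$-junction and at most $A+\frac18$ to a $v$-junction.
\item Suppose that the arm follows the first $i\le s-2$ ordinary windows of a half-word. By lemma~\ref{Lword}.(i) its cost without errors is $1-1/t$, where $t\le N-0.9$ is the sum of the first $i+1$ numbers $(\ga_j\ga_{j+1})^{-1}$. This is less than $A$, so the true cost is at most $A$.
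\item Suppose that the arm leaves a $v$-junction and follows all the ordinary windows. It may have one more site, which is in $J$ and is an end of the chain. Without errors it costs at most $A+1/(N^2A)$. So it costs at most $A+\frac18$.
\item Suppose that the arm leaves a $u$-junction and follows all the ordinary windows. By the third choice of radii, either the chain ends there, or it has one more site, its last, in the window of $v_e$. In the first case $-\mu\eta_{s-1}^2=\min_{\eta_s}(2\La\eta_s^2-2\eta_{s-1}\eta_s)$. So in both cases there is a term $\kappa\eta_s^2$ with $\kappa\ge A+\La+\theta$. By \eqref{full} the cost is at most $A+\theta+\e$.
\end{itemize}

Now let a $v$-junction be a stop, and set aside $\frac1{100}\eta^2$. If it has no complete arm, what remains of $2A+\La$ pays for both sides. If it has one, then after paying for the other side it keeps at least $A+\La-0.135$. By \eqref{full}, the cost to the $u$-junction at the other end of the complete arm is at most
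$$
A+\theta+\frac1{N^2(\La-0.135-\theta)}\ \le\ A+\e+\frac\e{6\La}.
$$
So every side of a $u$-junction is either a link to another $u$-junction, or costs at most $A+\e+\e/(6\La)$.

{\it Conclusion.} At a $u$-junction $V''=2(A+\e)+\e\hat V''$. The terms of a link are at least $D^2\cT_e$. Before normalization this equals $\e D^2\hat S_e-(A+\e)(\xi^2+\xi'^2)$. Normalization changes the second variation of a derived chain only at its two ends, by $O(\La^{-38})$. Since $\mu/2=1/(4\La)$, each derived chain together with its two outer sides contributes at least $\e\hat H^{\mu/2}$.
\end{proof}

\section{The diffeomorphism of the torus.}\label{s5}

\subsection{The sequence of systems.}
Let $\La_n=2^n\La_*$ with $\La_*$ large, and let $k_n$ be a nondecreasing sequence of orders. For theorem~\ref{TA} take $k_n=k$. For theorem~\ref{TB} take $k_0=2$; the rest of the sequence is chosen in \S\ref{ssmooth}.

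We build systems of levels $n=0,1,\dots$. The system of level $n$ is adapted to $\La_n$ and to a design of order $k_n$, and the system of level $n+1$ is its new system. The forces of level $n+1$ are determined by the design of level $n$, and their order selects the next design. None of this depends on the noise. There are finitely many designs of each order, so one threshold for $\La$ serves for all of them.

We must define the potential $V_n$ on $I\setminus J$. For $n\ge1$, (V3) at the previous level prescribes $V_n'(\pm1)$. We also let $V_n''$ be constant near $\pm1$, with the value that makes $V_{n-1}''=2\Th$ near the ends of $J$. For large $\La$ this constant exceeds the $2\Th$ of level $n$.

Conditions (V1)--(V3) prescribe the increment of $V_n'$ across each gap between windows. Inside a cell this increment is larger than $2\Th$ times the length of the gap, because the difference quotients in \S\ref{sdes} exceed $2.5\,\Th$. Between cells, and between the extreme windows and $\pm1$, it is at least $\La_n/2$. So we can fill in a smooth $V_n''\ge2\Th$. All the transitions can be made on lengths at least $\La_n^{-2}$. Thus
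\begin{equation}\label{Vm}
|V_n^{(m)}|\le C_m\La_n^{3m}\quad\text{on }I\setminus J,\qquad m\ge2,
\end{equation}
where $C_m$ depends only on $m$, $k_n$ and $k_{n-1}$.

\subsection{Level zero.}\label{szero}
On the torus any cell can follow any other. We use $h$ to penalize the transitions which the letters do not allow. Call a pair of cells $(c,c')$ {\it compatible} if the second letter of $c$ is the first letter of $c'$.

Let $0\le\chi_c\le1$ be a bump function equal to $1$ within $\frac1{50}$ of $m_c$ and supported within $\frac1{25}$ of it. Let $I_c=[m_c-\tau,m_c+\tau]$. Let $\beta_c$ be supported within $2\tau$ of $m_c$, with $\beta_c''=3$ on $I_c$ and $|\beta_c'|\le10\tau$. Put
$$
h_0(x,x')=\sum_{(c,c')\text{ incompatible}}\big[\beta_c(x)\chi_{c'}(x')+\chi_c(x)\beta_{c'}(x')\big].
$$
Fix a universal $\tau$ so small that $|\pa_1\pa_2h_0|\le\frac12$. We may assume that $\Th\ge10/\tau$, so that the windows of the cell $c$ lie in $I_c$. Then:
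\begin{itemize}
\item $h_0=0$ on $I_c\times I_{c'}$ for a compatible pair;
\item $D^2(xx'+h_0)\ge2(\xi^2+\xi'^2)$ on $I_c\times I_{c'}$ for an incompatible pair;
\item $\pa_1^2h_0\ge0$ if $x\in\bigcup I_c$, and $\pa_2^2h_0\ge0$ if $x'\in\bigcup I_c$.
\end{itemize}

Let $\sigma>0$ be very small. At level $0$ take $p_e=-3e/\sigma$ and $q_e=-e/\sigma$, so that $F_{ee'}=(e+3e')/\sigma$. Take $V_0'(\pm1)=\pm10/\sigma$. Since $1/\sigma$ is as large as we wish, we can also require $V_0''\ge C_0\La_*$ outside $\bigcup I_c$, where $C_0$ is a large constant.

Put $h(\sigma x,\sigma x')=\sigma^2h_0(x,x')$, extended periodically, and $W'(\sigma x)=\sigma V_0'(x)$ for $x\in I$. Extend $W'$ smoothly to $\R$, with $W''\ge C_0\La_*$ on the rest of the circle and $W'(x+1)=W'(x)+M$ for a large integer $M$.

The noise of level $0$ is the normalization of $\sigma^{-2}\vr(\sigma x,\sigma x')$, the same for the three letters. It satisfies (V5) if $\delta$ is small enough. By lemma~\ref{Lnoise}, (V5) then holds at all levels as long as the order is not changed.

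\subsection{Smoothness.}\label{ssmooth}
By (V3), the coordinate $x\in I$ of level $n$ parametrizes an interval $J_n\subset\R/\Z$ of length $2\sigma\prod_{i<n}\rho_i$. These intervals shrink to a point $x_*$. On $J_n$,
\begin{equation}\label{Wn}
W''=\sum_{i<n}2(A_i+\e_i)E_i+E_nV_n''(x),\qquad E_n=\prod_{i<n}\e_i .
\end{equation}
The potentials already constructed define $W'$ on each $J_n\setminus J_{n+1}$, and it is smooth away from $x_*$. Its increment across $J_n$ tends to $0$, so it is continuous at $x_*$. By \eqref{Vm} and \eqref{Wn}, $W''$ has a limit at $x_*$. For $m\ge3$ we have on $J_n\setminus J_{n+1}$
\begin{equation}\label{Wm}
|W^{(m)}|\le C_m\,\sigma^{2-m}\La_n^{3m}\prod_{i<n}\La_i^{-1+(m-2)/k_i}.
\end{equation}
If $k_n=k$ and $m\le k+1$, the product is at most $2^{-n(n-1)/(2k)}$. So $W^{(m)}\to0$ at $x_*$, and $W\in C^{k+1}$. Formula \eqref{Wn} now defines $V_n$ on all of $I$, with $V_n''\ge0$, and all the systems are adapted.

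For theorem~\ref{TB}, suppose that the current order is $k$ and keep it for a long time. At any given level the noises which come from $\cK$ are bounded in every $C^m$ norm. By \eqref{high} and induction on $m>D$, for each $m$ we eventually have $\|\pa^m\vr\|_\infty\le\La_n^{-40}$, uniformly on $\cK$. So (V5) eventually holds for the order $k+1$.

We pass to the order $k+1$ when this has happened, when $\La_n$ is above the threshold for that order, and when $\La_n$ exceeds the constants $C_m$, $m\le k+1$, which occur in \eqref{Vm} for the orders $k$ and $k+1$. Then $k_n\to\infty$. For fixed $m$ and large $n$ we have $C_m\le\La_n$ in \eqref{Wm}, and all but finitely many factors of the product are at most $\La_i^{-1/2}$. Hence $W\in C^\infty$. The number $\delta$ depends only on level $0$, and not on $\cK$.

\subsection{Proof of proposition~\ref{Pmain}.}
A $0$-edge is a pair of positions in $J_0$ with a letter. An $(n+1)$-edge is a link of level $n$ in which each step is replaced by the corresponding $n$-edge. For $n\ge1$ its positions lie in windows of level $0$ with compatible cells, where $h$ vanishes. So it is an orbit segment of $g$. The $n$-edges are parametrized by three copies of $I^2$.

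{\it Item (a).} An interior site of an $n$-edge is an interior site of a link of some level $i<n$. So it lies in $J_i\setminus J_{i+1}$. Let $X_n$ be the set of all the positions of $n$-edges. The positions of a link are $C\rho$-Lipschitz functions of its new coordinates $(x,x')$. Hence $X_n$ is covered by $3\prod_{i<n}(2N_i+2)$ intervals of length $\prod_{i<n}C\rho_i$. Thus $|X_n|\to0$.

{\it Item (b).} A derived chain has fewer sites than the chain it comes from. So by proposition~\ref{Pstep} and induction on the number of sites, $H^{\mu}\ge0$ for all chains of all levels.

Take an orbit of $g$ and cut it far from the support of $\xi$. Consider the maximal runs of sites with positions in the intervals $\sigma I_c$ modulo $1$ and with compatible consecutive cells. Give each step the letter shared by its two cells.

These runs are chains of level $0$. Indeed, by \eqref{EL0} the left side of \eqref{EL} belongs to $\sigma^{-1}\Z$. At a site in a window it is $O(\La_*)$, so it is zero.

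The remaining steps are estimated with \S\ref{szero}. A step between incompatible cells contributes at least $\xi^2+\xi'^2$. A step with an end outside the intervals $\sigma I_c$ costs at most $\mu/2$ to an end which is inside. It costs at most $C/\mu$ to an end which is outside, where this is absorbed by $W''\ge C_0\La_*$. Normalization costs less than $\mu/2$ at the ends of a chain.

Let us count as stops of level $0$ the sites outside the intervals and the ends of incompatible steps. Applying proposition~\ref{Pstep} at the levels $0,\dots,n-1$ we get
\begin{equation}\label{stops}
H(\xi)\ge c_n'\sum_{\text{stops of level}<n}\xi_j^2,\qquad c'_n>0 .
\end{equation}
By the last assertion of that proposition there is $N_n^*$ such that a site which belongs to no $n$-edge has a stop of level less than $n$ within distance $N_n^*$.

Since $H\ge0$, on any finite interval we can complete squares:
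$$
H(\xi)=\sum_ja_j(\xi_j+r_j\xi_{j+1})^2 .
$$
Each $a_j$ is at most the diagonal coefficient of $H$. It is bounded below because the next pivot is nonnegative. So $a_j$ and $|r_j|$ are bounded above and below by positive constants. Therefore $\xi_j^2$ is controlled by the value at a nearby stop and by the squares in between. Each term is used a bounded number of times, so \eqref{stops} implies (b).

{\it Item (c).} At level $n$ take three consecutive ordinary positions $b_{j-1},b_j,b_{j+1}$, with their letters. Move the middle one inside the inner half of its window so that \eqref{EL} holds. Replace the two steps by $n$-edges. This gives an orbit segment of $g$.

Let $\xi$ be $1$ at the middle site, $0$ at the two ends and beyond, and a Jacobi field along each $n$-edge. Eliminating the interior variables level by level gives $H(\xi)=E_n\big(V_n''+O(\La_n^{-20})\big)\le3E_n$. This tends to $0$, while $\sum\xi_j^2\ge1$. \qed

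\end{document}
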